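# Canonical extensions of exponential type and nef tangent bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold has nef tangent bundle if and only if its canonical extension is Stein and carries a plurisubharmonic exhaustion of at most linear growth along the fibres. This growth rate is optimal. It follows that, in every dimension, a canonical extension of a projective manifold is affine if and only if the tangent bundle is nef and big.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold. Its *canonical extension* $Z=Z_\omega\to X$ is the affine bundle modelled on $\Omega^1_X$ with class $[\omega]\in H^1(X,\Omega^1_X)$. Greb–Wong [GW] and Höring–Peternell [HP1] proposed two equivalences (see [Mü, Conjecture 1.5 and Remark 1.6]):

* $Z$ is Stein if and only if $T_X$ is nef.
* For projective $X$, the variety $Z$ is affine if and only if $T_X$ is nef and big.

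### Previous results

The implications starting from nefness are known. If $T_X$ is nef and big, then $Z$ is affine [HP1, Theorem 1.2]. Müller [Mü] proved that $Z$ is Stein if $T_X$ is nef, assuming that a nef tangent bundle on a Fano manifold is big. Wang [Wa] proved this assumption.

In the converse direction, $T_X$ is big if $Z$ is affine [GW, §4], and $\mathcal O_{\mathbb P(T_X)}(1)$ is pseudoeffective if $Z$ is Stein [HP1]. Nefness was known only in special cases. The Stein conjecture holds for projective surfaces by [HP1], [Mü] and recent work of Denisi–Höring [DH]. The affine conjecture holds for Fano threefolds [HP2].

### New results

Choose a smooth section of $Z\to X$ and a Hermitian metric on $\Omega^1_X$. Let $\rho\colon Z\to[0,\infty)$ be the fibrewise distance to the section. Other choices change $1+\rho$ by a bounded factor. A holomorphic function on $Z$ has *exponential type* if its modulus is at most $Ce^{C\rho}$ for some $C$. We abbreviate plurisubharmonic to psh.

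**Theorem A.** *For a compact Kähler manifold $(X,\omega)$ the following are equivalent.*

1. *$T_X$ is nef.*
2. *$Z_\omega$ embeds as a closed submanifold of some $\mathbb C^N$ by functions of exponential type.*
3. *$Z_\omega$ is Stein and has a psh exhaustion $\varphi$ with $\varphi\le C(1+\rho)$ for some $C$.*

This strengthens the conclusion of Müller's theorem and turns it into an equivalence. Linear growth cannot be replaced by $o(\rho)$; see Remark 5.

**Theorem B.** *For a projective manifold $X$ the following are equivalent.*

1. *$Z_\omega$ is affine for some Kähler class.*
2. *$Z_\omega$ is affine for every Kähler class.*
3. *$T_X$ is nef and big.*
4. *$X$ is Fano and $T_X$ is nef.*

The new part of Theorem B is that (1) forces $T_X$ to be nef. This proves the affine conjecture in all dimensions.

Conjecture 1.1 of [HP2] predicts further that $X$ is rational homogeneous if $Z$ is affine. The Campana–Peternell conjecture predicts the same for Fano manifolds with nef tangent bundle. It is known in dimension at most five (see [Ka] and its references), and dimension six is announced in [OA]. Theorem B therefore gives:

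**Corollary C.** *In each dimension, Conjecture 1.1 of [HP2] is equivalent to the Campana–Peternell conjecture. In particular, a projective manifold of dimension at most five has an affine canonical extension if and only if it is rational homogeneous.*

We do not prove that Steinness without a growth condition implies nefness. By Theorem A, that question is equivalent to asking whether every Stein canonical extension has a psh exhaustion of at most linear growth.

### Method

Rescaling the fibres by $t\to0$ degenerates $Z$ to $T^*X$. We minimise a functional on holomorphic discs in $Z$ and show that the infimum is concave in $-\log t$. The holomorphic symplectic form of $Z$ converts the Euler–Lagrange equation of a minimising disc into a holomorphic vector field along the disc, and this field moves the disc from one scale to another. Concavity then carries estimates from $Z$ to $T^*X$.

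The disc functionals are those of Poletsky theory [Ma]. The holomorphic dual of an extremal disc goes back to Lempert [Le]. Donaldson [Do] used the symplectic geometry of $Z$ to study discs and the Monge–Ampère equation. Wang's theorem is used only for A(1)⇒(2) and B(4)⇒(3).

## 2. Symplectic geometry and discs

Locally write $\omega=i\partial\bar\partial h=i\sum g_{j\bar k}\,dz^j\wedge d\bar z^k$. We realise $Z$ as the smooth manifold $T^*X$, with points $\eta=\sum\eta_j\,dz^j$ and holomorphic coordinates
$$z^j,\qquad p_j=\eta_j+\partial h/\partial z^j .$$
Changing $h$ to $h'$ translates $p$ by the closed holomorphic form $\partial(h'-h)$. This cocycle represents a nonzero multiple of $[\omega]$, so it defines the canonical extension. We take $\rho=|\eta|$ and put $q=\rho^2$.

The following are globally defined on $Z$:
$$\sigma=\sum dp_j\wedge dz^j,\qquad \theta=\sum\eta_j\,dz^j=\sum p_j\,dz^j-\partial h,\qquad E=\sum\eta_j\,\partial_{p_j}.$$
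The form $\sigma$ is holomorphic and symplectic, and $\sigma(E,\cdot)=\theta$. For a smooth function $a$, put
$$H_a=\sum\big(a_{p_j}\partial_{z^j}-a_{z^j}\partial_{p_j}\big).$$
Then $\sigma(H_a,\cdot)=-\partial a$, and $H_a$ is holomorphic if $a$ is. For $\lambda\in\mathbb R$ define
$$\xi_\lambda=E+\lambda H_q,\qquad\text{so that}\qquad \sigma(\xi_\lambda,\cdot)=\theta-\lambda\,\partial q. \tag{1}$$

For a $(1,0)$-vector $Y$ on $Z$, put $g(Y)=\sum g_{j\bar k}\,dz^j(Y)\,\overline{dz^k(Y)}$. Let $\mathcal Lq(Y)$ be the complex Hessian of $q$ evaluated on $(Y,\bar Y)$.

**Lemma 1.** *There are a constant $K\ge0$ and a real function $\kappa$ on $Z$ with $|\kappa|\le K$ such that, for all $\lambda$,*
$$\partial q(\xi_\lambda)=q,\qquad Q(\lambda):=g(\xi_\lambda)+\lambda\big(\mathcal Lq(\xi_\lambda)-q\big)=\lambda^2q\,(3+2\lambda+\kappa\lambda q).$$

*Proof.* Choose coordinates centred at the base point and a potential with $h=|z|^2+O(|z|^4)$. Then
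$$q=|p-\bar z|^2+\sum c_{j\bar k}(z)\,p_j\bar p_k+O(|z|^3),$$
where $c_{j\bar k}$ is the quadratic part of the inverse metric. At $z=0$ we have $\partial q=\bar p\cdot dp-p\cdot dz$, so
$$\xi_\lambda=(1+\lambda)\,p\cdot\partial_p+\lambda\,\bar p\cdot\partial_z .$$
Hence $\partial q(\xi_\lambda)=q$, $g(\xi_\lambda)=\lambda^2q$, and
$$\mathcal Lq(\xi_\lambda)=(1+\lambda)^2q+\lambda^2q+\kappa\lambda^2q^2 .$$
Here $\kappa$ is a component of the curvature tensor on unit vectors, which is bounded because $X$ is compact. Substitution gives the formula for $Q$. ∎

From now until the end of Section 4, **assume that $Z$ is Stein**. Fix any closed embedding $Z\subset\mathbb C^N$, with coordinates $y_1,\dots,y_N$. By the Docquier–Grauert theorem there is a holomorphic retraction $\Pi$ from a neighbourhood of $Z$ onto $Z$.

Let $\mathcal D$ be the set of bounded holomorphic maps from the unit disc $\Delta$ to $\mathbb C^N$ with values in $Z$. Such maps have boundary values in $Z$ almost everywhere. We write $\langle\,\cdot\,\rangle$ for the mean over the unit circle. For $f\in\mathcal D$ put
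$$T(f)=\frac2\pi\int_\Delta\log\frac1{|\zeta|}\;g(f'(\zeta))\,d\mathrm{Area}(\zeta)\ \ge 0 .$$
This is finite by the Littlewood–Paley identity, since $g(f')\le C|f'|^2$. It depends only on the projection of $f$ to $X$.

A *field along $f$* is a bounded holomorphic map $Y\colon\Delta\to\mathbb C^N$ with $Y(\zeta)\in T_{f(\zeta)}Z$ for all $\zeta$. For small $s\in\mathbb C$ it defines discs $f_s=\Pi(f+sY)\in\mathcal D$.

**Lemma 2.** *The function $s\mapsto T(f_s)$ is smooth near $0$. At $s=0$,*
$$\partial_sT(f_s)=\theta(Y(0))-\langle\theta(Y)\rangle,\qquad \partial_s\partial_{\bar s}T(f_s)=\langle g(Y)\rangle-g(Y(0)).$$

*Proof.* Write $\dot f_s=\partial_sf_s$. On the bidisc with coordinates $(s,\zeta)$, the pullback of $\omega$ has a real potential $\tilde h$. The local formula for $\theta$ shows that $\theta(\dot f_s)+\partial_s\tilde h$ is holomorphic. For $r<1$, Jensen's formula gives $T(f_s(r\,\cdot))=\langle\tilde h(s,r\,\cdot)\rangle-\tilde h(s,0)$. By the mean value property,
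$$\partial_sT(f_s(r\,\cdot))=\theta(\dot f_s(0))-\langle\theta(\dot f_s(r\,\cdot))\rangle .$$
Integrate along segments in $s$ and let $r\to1$. By monotone and bounded convergence, the identity also holds for $r=1$. Its right side is smooth in $s$. The second formula follows from $\partial_{\bar s}\,\theta(\dot f_s)=-g(\dot f_s)$. ∎

## 3. The concavity theorem

Fix $c>0$. A *$c$-profile* is a smooth function $\Psi\colon[0,\infty)\to[0,\infty)$ that vanishes on $[0,1]$, is constant near infinity, and satisfies $0\le x\Psi'(x)\le c$.

For $w\ge0$ write $t=e^{-w}$. Given a $c$-profile $\Psi$, define
$$\chi_w=(2-t)\sqrt{1+t^2q},$$
$$J(f,w)=T(f)+\langle\chi_w(f)\rangle-\Psi\big(t^2q(f(0))\big),\qquad I(w)=\inf_{f\in\mathcal D}J(f,w).$$
Then $-\sup\Psi\le I\le2$, the upper bound coming from a constant disc with $q=0$. Define $t_0=e^{-w_0}<1$ by
$$t_0\big(4(5+K)+Kc^3\big)=\tfrac18 . \tag{2}$$

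**Theorem 3.** *For every $c$-profile, $I$ is concave and nondecreasing on $[w_0,\infty)$.*

We use the Borwein–Preiss variational principle in the following form. It is [BZ, Theorem 2.5.2] with the squared distance as gauge and weights summing to $\varepsilon$.

> Let $S$ be a closed bounded subset of a Hilbert space. Let $G\colon S\to\mathbb R\cup\{+\infty\}$ be lower semicontinuous, bounded below and somewhere finite, and let $\varepsilon>0$. Then there are $y\in S$ with $G(y)\le\inf G+\varepsilon$, and a countable convex combination $v$ of points of $S$, such that $y$ minimises $G+\varepsilon\|\cdot-v\|^2$ on $S$.

*Proof of Theorem 3.* A concave function that is bounded below on $[w_0,\infty)$ is nondecreasing, so it suffices to prove concavity. Suppose it fails. Then there are $w_0\le w_1<w_2$ and an affine function $\ell$, equal to $I$ at $w_1$ and $w_2$, such that
$$\mu:=\inf_{[w_1,w_2]}(I-\ell)<0 .$$

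**Step 1: a perturbed minimiser.** For $R\ge1$, let $\mathcal D_R$ consist of the $f\in\mathcal D$ with $q(f)\le R^2$ almost everywhere on the circle. The set $\{q\le R^2\}$ is compact. By the maximum principle, all discs in $\mathcal D_R$ lie in one compact subset of $Z$. Thus $\mathcal D_R$ is closed and bounded in the Hardy space $H^2(\Delta,\mathbb C^N)$.

Introduce the barrier
$$u=\frac q{R^2-q},\qquad b=Ru,$$
with value $+\infty$ where $q=R^2$. On $\mathcal D_R\times[w_1,w_2]$ put
$$G(f,w)=J(f,w)-\ell(w)+\langle b(f)\rangle .$$
By Fatou's lemma, $G$ is lower semicontinuous. Its infimum $\mu_R$ is at least $\mu$. Moreover $\mu_R\to\mu$ as $R\to\infty$, because $b\to0$ uniformly on compact sets.

Take $R$ large and $\varepsilon\in(0,1)$ small, so that $\mu_R+\varepsilon<0$. The variational principle gives a pair $(f,w)$ with $G(f,w)\le\mu_R+\varepsilon$ that minimises
$$\tilde G(f,w)=G(f,w)+\varepsilon\|f-v\|_{H^2}^2+\varepsilon(w-w_*)^2 .$$
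Here $w_*\in[w_1,w_2]$ and $\|v\|_\infty\le C_R$. Constants $C_R$ may depend on $R$, but not on $\varepsilon$ or on the minimiser.

Since $G\ge0$ when $w\in\{w_1,w_2\}$, we have $w_1<w<w_2$. Since $J-\ell\ge\mu$, we also have
$$\langle b(f)\rangle\le\mu_R-\mu+\varepsilon . \tag{3}$$
From now on, functions on $Z$ are evaluated on the boundary values of $f$, unless we refer to the centre $f(0)$.

**Step 2: the first variation.** Put $A=\sqrt{1+t^2q}$ and
$$\lambda_0=\frac{\partial\chi_w}{\partial q}=\frac{(2-t)t^2}{2A},\qquad \lambda_1=\frac{db}{dq}=\frac{(1+u)^2}R,\qquad\lambda=\lambda_0+\lambda_1 .$$
At the centre put $\nu=t^2\,\Psi'\big(t^2q(f(0))\big)$.

Call a field $Y$ along $f$ *admissible* if $(1+u)|Y|$ is essentially bounded on the circle. Since $1+u=R^2/(R^2-q)$, an admissible field satisfies
$$R^2-q(f_s)\ge\tfrac12\big(R^2-q(f)\big)$$
on the circle for small $s$. In particular $f_s\in\mathcal D_R$. Also $|d^jb/dq^j|\le C_R(1+u)^{j+1}$ for $j=1,2$. So the derivatives of $b(f_s)$ in $s,\bar s$ of order at most two are bounded by a multiple of $1+u$, which is integrable by (3). We may therefore differentiate $\tilde G$ twice under the integral sign.

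On the circle define
$$W=\varepsilon\sum_l\overline{(f_l-v_l)}\;H_{y_l}(f),\qquad |W|\le C_R\,\varepsilon .$$
By Lemma 2 and (1), the equation $\partial_s\tilde G(f_s,w)|_{s=0}=0$ reads
$$\big\langle\sigma(\xi_\lambda+W,\,Y)\big\rangle=\sigma\big(\xi_\nu,\,Y(0)\big)\qquad\text{for all admissible }Y. \tag{4}$$

Let $k$ be the outer function with $|k|=(1+u)^{-3}$ on the circle and $k_0:=k(0)>0$. It exists because $u$ is integrable. We have $|k|\le1$ and
$$\langle|1-k|^2\rangle\le2(1-k_0)\le-2\log k_0=6\langle\log(1+u)\rangle\le\frac{6\langle b\rangle}R . \tag{5}$$

Consider the $\mathbb C^N$-valued function $\Xi=k(\xi_\lambda+W)$ on the circle. It satisfies $|\Xi|\le C_R/(1+u)$. Apply (4) to the admissible fields $Y=\zeta^jk\,H_{y_l}(f)$ with $j\ge0$. Since $\sigma(\,\cdot\,,H_{y_l})=dy_l$, we obtain
$$\langle\Xi\rangle=k_0\,\xi_\nu,\qquad\langle\zeta^j\,\Xi\rangle=0\quad(j\ge1).$$
Hence $\Xi$ extends to a bounded holomorphic map on $\Delta$ with $\Xi(0)=k_0\xi_\nu$. The bounded holomorphic map $d\Pi_f(\Xi)-\Xi$ has zero boundary values, so it vanishes. Thus $\Xi$ is an admissible field along $f$.

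**Step 3: the second variation.** Vary the disc and the scale together:
$$f_s=\Pi(f+s\Xi),\qquad w(s)=w+\operatorname{Re}s .$$
Since $w$ is an interior point, minimality gives
$$0\le\partial_s\partial_{\bar s}\,\tilde G(f_s,w(s))\big|_{s=0}. \tag{6}$$
The term $\ell$ contributes zero, and the two $\varepsilon$-terms contribute at most $C_R\varepsilon$. By Lemma 2, the rest is a contribution from the centre plus a mean over the circle.

We first record a pointwise formula. Let $z(s)$ be a holomorphic curve in $Z$ with $z'(0)=k\xi_\lambda$, for numbers $k\in\mathbb C$ and $\lambda\in\mathbb R$. Put $x(s)=t^2|e^{-s}|^2q(z(s))$. Since $\partial q(\xi_\lambda)=q$, at $s=0$ we have
$$x_s=(k-1)x,\qquad x_{s\bar s}=t^2\Big(q\,|1-k|^2+|k|^2\big(\mathcal Lq(\xi_\lambda)-q\big)\Big). \tag{7}$$

*The centre.* By (7), applied to $k_0\xi_\nu$, its contribution is
$$-k_0^2\,Q(\nu)-(x\Psi'+x^2\Psi'')(1-k_0)^2 .$$
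We have $0\le\nu q\le c$, and $\nu=0$ unless $t^2q\ge1$. By Lemma 1, $-Q(\nu)\le K\nu^3q^2\le Kc^3t^2$. By (5), the centre therefore contributes at most
$$Kc^3t^2+C_\Psi\langle b\rangle, \tag{8}$$
where $C_\Psi$ depends only on $\Psi$.

*The circle.* For a holomorphic curve $z(s)$ through a boundary value of $f$, with $z'(0)=Y$, put
$$B(Y)=g(Y)+\partial_s\partial_{\bar s}\big[\chi_{w(s)}(z(s))+b(z(s))\big]_{s=0}.$$
The circle contributes $\langle B(\Xi)\rangle$. The function $B$ is a polynomial of degree two in $(Y,\bar Y)$, with coefficients bounded by $C_R(1+u)^3$. Both $\Xi$ and $k\xi_\lambda$ are bounded by $C_R$, and they differ by at most $C_R\,\varepsilon(1+u)^{-3}$. Hence
$$B(\Xi)\le B(k\xi_\lambda)+C_R\,\varepsilon .$$

To compute $B(k\xi_\lambda)$, write $\chi=a(s)A(x(s))$, where $a(s)=2-te^{-\operatorname{Re}s}$ and $A(x)=\sqrt{1+x}$. At $s=0$ we have $a_s=t/2$ and $a_{s\bar s}=-t/4$. So
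$$\chi_{s\bar s}=-\tfrac t4A+tA'x\,(\operatorname{Re}k-1)+aA''|x_s|^2+aA'x_{s\bar s}.$$
The two middle terms are nonpositive, and $aA't^2=\lambda_0$. With primes on $b$ denoting derivatives in $q$,
$$b_{s\bar s}=|k|^2\Big(\lambda_1\big(\mathcal Lq(\xi_\lambda)-q\big)+qb'+q^2b''\Big).$$
Adding these and using (7), we get
$$B(k\xi_\lambda)\le-\tfrac t4A+|k|^2Q(\lambda)+\lambda_0q\,|1-k|^2+|k|^2(qb'+q^2b''). \tag{9}$$

We estimate the last three terms of (9).

* Put $P(\lambda)=\lambda^2q(3+2\lambda+K\lambda q)$. Then $Q(\lambda)\le4P(\lambda_0)+4P(\lambda_1)$. From $\lambda_0\le t^2/A$ we get $\lambda_0\le1$, $\lambda_0^2q\le t^2$ and $\lambda_0q\le A$. So $P(\lambda_0)\le(5+K)t^2A$. From $q\lambda_1=Ru(1+u)$ we get $P(\lambda_1)\le(5+K)\,b\,(1+u)^5$. Therefore
$$|k|^2Q(\lambda)\le4(5+K)(t^2A+b).$$
* Since $\lambda_0q\le A\le2R$, (5) gives $\langle\lambda_0q\,|1-k|^2\rangle\le12\langle b\rangle$.
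* We have $qb'+q^2b''=Ru(1+u)(1+2u)$, so the last term is at most $2b$.

**Step 4: the contradiction.** Insert these estimates and (8) into (6):
$$0\le\Big(-\tfrac t4+4(5+K)t^2\Big)\langle A\rangle+Kc^3t^2+C\langle b\rangle+C_R\,\varepsilon .$$
Here $C$ depends only on $K$ and $\Psi$. Since $\langle A\rangle\ge1$ and $t\le t_0$, (2) shows that the first two terms sum to at most $-t/8$. With (3) this yields
$$\tfrac18e^{-w_2}\le C(\mu_R-\mu+\varepsilon)+C_R\,\varepsilon .$$
Let $\varepsilon\to0$ and then $R\to\infty$. The right side tends to zero, a contradiction. ∎

## 4. Proof of Theorem A, (3)⇒(1)

After multiplying $\varphi$ by a positive constant and subtracting a constant, we may assume $\varphi\le\rho$. The submean inequality on circles of radius $r\to1$ gives
$$\varphi(f(0))\le\langle\rho(f)\rangle\qquad(f\in\mathcal D). \tag{10}$$

**Lemma 4.** *Let $c>0$ and let $t_0$ be given by (2). There is $x_0\ge1$ such that, for all $f\in\mathcal D$ and $0<t\le t_0$,*
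$$c\log\frac{t^2q(f(0))}{x_0}\le T(f)+2\Big\langle\sqrt{1+t^2q(f)}\Big\rangle .$$

*Proof.* Since $\varphi$ is an exhaustion, we can choose $x_0\ge1$ such that
$$\tfrac{t_0}2\,\varphi\ge3+c\log16\qquad\text{on }\{t_0^2q\ge x_0\}.$$
Let $\Psi$ be any $c$-profile vanishing on $[0,x_0]$, and put $w'=w_0+\log4$. We have
$$\chi_{w_0}\ge t_0\rho,\qquad\chi_{w'}\le2+\tfrac{t_0}2\rho,\qquad\Psi(x)-\Psi(x/16)\le c\log16 .$$
Together with (10), these give
$$J(f,w_0)\ge J(f,w')+\tfrac{t_0}2\,\varphi(f(0))-2-c\log16 .$$

If $t_0^2q(f(0))\ge x_0$, Theorem 3 now gives $J(f,w_0)\ge I(w')+1\ge I(w_0)+1$. Otherwise the $\Psi$-term vanishes and $J(f,w_0)\ge0$. Hence
$$I(w_0)\ge\min\{0,\ I(w_0)+1\}.$$
Since $I(w_0)$ is finite, this forces $I(w_0)\ge0$. By Theorem 3 again, $I\ge0$ on $[w_0,\infty)$. So for all $f$ and all $t\le t_0$,
$$\Psi\big(t^2q(f(0))\big)\le T(f)+2\Big\langle\sqrt{1+t^2q(f)}\Big\rangle .$$
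The supremum of $\Psi(x)$ over the allowed profiles is $c\log^+(x/x_0)$, which proves the lemma. ∎

Now give $T^*X$ its usual complex structure. Let $\alpha$ be a holomorphic map from a neighbourhood of $\overline\Delta$ to $T^*X$, with projection $\gamma$ to $X$. An affine bundle over a disc has a holomorphic section, so $\gamma$ lifts to a holomorphic map $f_0$ into $Z$ near $\overline\Delta$.

Apply Lemma 4 to $f=f_0+\alpha/t$. Then $T(f)=T(\gamma)$, and $t^2q(f)\to|\alpha|^2$ uniformly on $\overline\Delta$ as $t\to0$. Therefore
$$c\log\frac{|\alpha(0)|^2}{x_0}\le T(\gamma)+2\Big\langle\sqrt{1+|\alpha|^2}\Big\rangle . \tag{11}$$

Call a function $U$ on an open subset of $T^*X$ *$\omega$-psh* if $U+h$ is psh for each local potential $h$ of $\omega$. Let $U$ be the largest $\omega$-psh function on $T^*X$ with $U\le2\sqrt{1+|\eta|^2}$. It exists because this bound is continuous and the zero function is a competitor.

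Magnússon's version of the Poletsky–Rosay disc formula [Ma, Theorem 1.1] applies to any closed positive $(1,1)$-form on a connected complex manifold. For the pullback of $\omega$ to $T^*X$, it states that $U(\eta)$ is the infimum of the right side of (11) over all such discs with $\alpha(0)=\eta$. Hence
$$c\log(|\eta|^2/x_0)\le U(\eta)\le2\sqrt{1+|\eta|^2}.$$

By maximality, $U$ is invariant under the circle action on the fibres. Kiselman's minimum principle [Ki] states that if a psh function on $\Omega\times\mathbb C$ is independent of the imaginary part of the last variable, then its infimum over that variable is psh. So
$$V(\eta)=\inf_{\tau\in\mathbb C}\big(U(e^\tau\eta)-2c\operatorname{Re}\tau\big)$$
is $\omega$-psh away from the zero section. The function $V-c\log|\eta|^2$ is $\mathbb C^*$-invariant and takes values in $[-c\log x_0,\,2\sqrt2]$. It descends to a bounded function $\psi$ on the bundle $\pi\colon\mathbb P(T_X)\to X$ of lines in $T^*X$.

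Let $\Theta$ be the curvature form of $\mathcal O_{\mathbb P(T_X)}(1)$ whose pullback is $i\partial\bar\partial\log|\eta|^2$. We have shown that
$$c\,\Theta+\pi^*\omega+i\partial\bar\partial\psi\ge0 .$$
This current has bounded local potentials, hence zero Lelong numbers. By Demailly's regularisation theorem [De], the class of such a current is nef. Thus $[\Theta]+c^{-1}\pi^*[\omega]$ is nef for every $c>0$. Letting $c\to\infty$ shows that $T_X$ is nef. ∎

## 5. Proof of Theorem A, (1)⇒(2)⇒(3)

If $\Phi$ is an embedding as in (2), then $Z$ is Stein and $\varphi=\log(1+|\Phi|^2)$ satisfies (3). It remains to prove (1)⇒(2).

Assume that $T_X$ is nef. We use the structure theorem of Demailly–Peternell–Schneider and Cao, together with Müller's description of the canonical extension [Mü, Theorem 2.1, Corollary 3.8, Remarks 3.7 and 3.9]. They give a finite étale cover
$$X'=(\mathbb C^m\times F)/\Lambda\longrightarrow X,$$
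where $\Lambda\subset\mathbb C^m$ is a lattice and $F$ is Fano with nef tangent bundle. They also give a fibrewise affine isomorphism over $X'$,
$$Z':=Z\times_XX'\cong(\tilde Z\times Z_F)/\Lambda .$$
Here $\tilde Z$ is the pullback to $\mathbb C^m$ of a canonical extension of $\mathbb C^m/\Lambda$, and $Z_F$ is a canonical extension of $F$. The group $\Lambda$ acts diagonally, and acts on $Z_F$ by automorphisms of the affine bundle. Since $X'$ is compact, the isomorphism preserves our growth conditions.

**The torus factor.** Represent the Kähler class of the torus by a flat metric, with potential $|z|^2$. Then $\tilde Z=\mathbb C^{2m}$ with coordinates $(z,p)$, where $p=\eta+\bar z$. An element $a\in\Lambda$ acts by translation by $(a,\bar a)$. If $a_1,\dots,a_{2m}$ is a basis of $\Lambda$, the vectors $(a_j,\bar a_j)$ form a complex basis of $\mathbb C^{2m}$. Let $\tau_1,\dots,\tau_{2m}$ be the dual coordinates. For $z$ in a bounded fundamental domain, $|\tau|\le C(1+\rho)$.

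**The Fano factor.** By [Wa, Theorem A], $T_F$ is big. By [HP1, Theorem 1.2], $Z_F$ is then affine. Its coordinate ring is the union of the finite-dimensional spaces $\mathcal A_e$ of holomorphic functions that are polynomial of degree at most $e$ on the fibres. Each $\mathcal A_e$ is $\Lambda$-invariant. For large $e$, evaluation gives a $\Lambda$-equivariant closed embedding $\iota\colon Z_F\to\mathcal A_e^*$ of polynomial growth.

**An embedding of $Z'$.** Let $M_j$ be the linear map by which $a_j$ acts on $\mathcal A_e^*$. Choose a logarithm $L_j$ of $M_j$ that is a polynomial in $M_j$. The $L_j$ then commute. The map
$$(\tau,v)\longmapsto\Big(e^{2\pi i\tau_1},\dots,e^{2\pi i\tau_{2m}},\ \exp\big(-\textstyle\sum_j\tau_jL_j\big)v\Big)$$
is $\Lambda$-invariant and induces a biholomorphism
$$(\mathbb C^{2m}\times\mathcal A_e^*)/\Lambda\cong(\mathbb C^*)^{2m}\times\mathcal A_e^* .$$
Compose it with $\mathrm{id}\times\iota$ and add the coordinates $e^{-2\pi i\tau_j}$. This gives a closed embedding $\Phi'$ of $Z'$ into a complex vector space. Its components have exponential type, by the bounds on $\tau$ and $\iota$.

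**Descent to $Z$.** Let $d$ be the degree of $Z'\to Z$. For each monomial $P$ of degree at most $2d$, define
$$\Phi_P(z)=\sum_{z'\mapsto z}P(\Phi'(z')),\qquad z\in Z.$$
These are holomorphic functions of exponential type. Polynomials of degree at most $2d$ realise arbitrary values at $2d$ distinct points, and arbitrary first-order jets at $d$ distinct points. So $\Phi=(\Phi_P)_P$ is an injective immersion. By Newton's identities, a bound on $\Phi(z)$ bounds every coordinate of every $\Phi'(z')$ with $z'\mapsto z$. So $\Phi$ is proper, and hence a closed embedding. ∎

**Remark 5 (optimality).** If $X$ is a torus, then $Z=\mathbb C^{2m}/\mathbb Z^{2m}$ and $\rho$ is comparable to $|\operatorname{Im}\tau|$. Let $\varphi$ be psh with $\varphi\le o(\rho)$ at infinity. Its maximum over $\operatorname{Re}\tau$ is a convex function of $\operatorname{Im}\tau$ with sublinear upper growth, hence is constant. So $\varphi$ is bounded above and is not an exhaustion.

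## 6. Proof of Theorem B

(1)⇒(3). Regular functions on $Z$ are polynomial of bounded degree along the fibres, so they have polynomial growth in $\rho$. An affine $Z$ therefore satisfies Theorem A(2), and $T_X$ is nef. It is big by [GW, §4].

(3)⇒(2) is [HP1, Theorem 1.2], and (2)⇒(1) is trivial.

(3)⇒(4). If $T_X$ is nef and $c_1(X)^{\dim X}=0$, then all Chern numbers of $X$ vanish [DPS, Corollary 2.6]. If $T_X$ is nef and big, the top self-intersection of $\mathcal O_{\mathbb P(T_X)}(1)$ is a positive Chern number. Hence $c_1(X)^{\dim X}>0$, and a manifold with nef tangent bundle and this property is Fano [DPS, Proposition 3.10].

(4)⇒(3) is [Wa, Theorem A]. ∎
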